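\documentclass[10pt]{article}
\usepackage{amsmath, amssymb, amsthm, fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\I}{\mathbb{I}}
\newcommand{\OK}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Aa}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\lev}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Pp}{\mathfrak{P}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\mat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
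\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}

\title{On the $p$-part of the Galois level of a non-CM Hida family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime and $\rho$ the Galois representation of a non-CM Hida family. Under hypotheses on the residual representation, Lang proved that $\im\rho$ contains a congruence subgroup of some nonzero level. We remove these hypotheses and compute the exact order of the level along every prime divisor above $p$. The order is zero unless $\rho$ becomes induced modulo the divisor. In that case it is the order of an explicit constant, read off from the restrictions of $\rho$ to the decomposition groups at the primes dividing the tame level. Up to a unit the constant is $p^{2m}$ or $\zeta+\zeta^{-1}-2$, with $\zeta$ a $p$-power root of unity, and all of these values occur. In particular the level is prime to $p$ if no prime dividing the tame level is $\pm1$ modulo $p$. The main ingredient is the nonvanishing modulo $p$ of all Kolyvagin derivatives at inert primes of a system of anticyclotomic elliptic units.
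\end{abstract}

\section{Introduction}
Let $F$ be a Hida family without complex multiplication and let $\rho$ be its Galois representation. One says that $\im\rho$ is large if it contains a congruence subgroup. The coefficient ring of $F$ has dimension two, so a congruence subgroup usually has infinite index, and the strength of such a statement depends on the divisor of its level. The components of this divisor in characteristic zero affect only the members of $F$ near finitely many weights. A component in characteristic $p$ shrinks the image for every member at once. These components form the $\mu$-invariant of the problem, and they are the subject of this paper.

Large image theorems for classical forms are due in general to Ribet \cite{R85} and Momose \cite{Mo}. Families with large residual image were treated by Boston \cite[Appendix]{MW} and Fischman \cite{Fi}. Hida \cite{H15} found, under a regularity condition at $p$, a congruence subgroup of $\SL_2(\Z_p[[T]])$ in $\im\rho$, and he bounded its level by $p$-adic $L$-functions. Lang \cite[Theorem 2.4]{La} replaced $\Z_p[[T]]$ by the ring $\I_0$ fixed by the conjugate self-twists of $F$. She assumed that the residual representation is absolutely irreducible and regular at $p$ in a suitable sense, and that the residue field is not $\F_3$. Building on work of Bella\"iche \cite{Be}, Conti, Lang and Medvedovsky \cite{CLM} gave an algebraic version for regular residual representations. They also showed that the adjoint trace ring is the optimal coefficient ring. The theorems of \cite{La} and \cite{CLM} on general residual images assert that the level is nonzero and do not compute it.

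The closest earlier work in characteristic $p$ is Hida's paper \cite{H13}. For $p\geq5$, and under further hypotheses, it shows that the image of $\rho$ modulo a prime divisor above $p$ contains an open subgroup of $\SL_2(\F_p[[T]])$. Its inputs are the vanishing of the $\mu$-invariants of the Kubota--Leopoldt and anticyclotomic Katz $p$-adic $L$-functions, together with the anticyclotomic main conjecture.

We treat every odd $p$, every tame level and every residual representation. In this generality the level need not be prime to $p$, and its $p$-part can be arbitrarily deep. We prove that this happens only for a local reason, and that local data give the depth exactly. The formula resembles Hsieh's local formula for analytic $\mu$-invariants \cite{Hs}, although it involves a minimum rather than a sum. To obtain an equality one has to control Selmer groups with transverse local conditions at an arbitrary set of inert primes. That is the main new point of the proof.

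We do not treat $p=2$, and we do not compute the components of the level in characteristic zero.

\section{Main theorems and structure of paper}
Let $p>2$, let $\Lambda=\Z_p[[T]]$, and let $F$ be a primitive cuspidal $p$-ordinary Hida family of tame level $N$ and Nebentypus $\chi$. Throughout, $F$ does not have CM. We write $Q(B)$ for the field of fractions of a domain $B$, and $\m_B$ for the maximal ideal of a local ring $B$. Let $I_\ell\subset D_\ell\subset G_\Q$ be inertia and decomposition groups at $\ell$.

Put $\I'=\Lambda[\chi][a(\ell,F):\ell\nmid Np]$. A conjugate self-twist of $F$ is a $\Lambda$-linear automorphism $\sigma$ of $Q(\I')$ such that $\sigma(a(\ell,F))=\eta(\ell)a(\ell,F)$ for some Dirichlet character $\eta$ and almost all $\ell$. Let $\I_0$ be the subring of $\I'$ fixed by all of them. Let $\I\supseteq\I'$ be a normal domain, finite over $\Lambda$, which contains the coefficients of $F$. Our results do not depend on this choice. We use the following properties of the representation $\rho:G_\Q\to\GL_2(Q(\I))$ attached to $F$ \cite{H86}, \cite{Wi}.
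\begin{enumerate}
\item It is absolutely irreducible and unramified outside $Np$. It acts continuously on a finitely generated $\I$-module $M$ spanning $Q(\I)^2$.
\item Its determinant is $\chi$ times a character with values in $\Lambda^\times$. After adjoining roots of unity to $\I$, we assume that all values of $\det\rho$ are squares in $\I$.
\item The group $D_p$ stabilizes a line. Some element of $I_p$ acts trivially on the quotient, and acts on the line by an element $t\in\Lambda$ with $t\equiv1+T\bmod p$.
\end{enumerate}

For a subring $B\subseteq\I$ and an ideal $\Aa$ of $B$, let $\Gamma_B(\Aa)=\ker(\SL_2(B)\to\SL_2(B/\Aa))$. We call $\rho$ \emph{$B$-full} if $\im\rho$ contains a $\GL_2(Q(\I))$-conjugate of $\Gamma_B(\Aa)$ for some $\Aa\neq0$. To define a level without choosing a basis, we borrow the invariant quaternion algebra from the theory of Kleinian groups \cite[Chapter 3]{MaRe}.

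\begin{definition}
The \underline{adjoint trace ring} $A$ is the closed subring of $\I$ generated by the elements $(\tr\rho(g))^2/\det\rho(g)$. Let $R$ be the $A$-algebra generated by the matrices $\rho(g)^2/\det\rho(g)$. For an ideal $\Aa$ of $A$ put
\[
\Gamma_R(\Aa)=\{x\in1+\Aa R:\det x=1\}.
\]
The \underline{level} $\lev$ of $F$ is the largest ideal of $A$ such that $\Gamma_R(\lev)\subseteq\im\rho$.
\end{definition}

We shall see that a largest such ideal exists, that $Q(A)=Q(\I_0)$, and that in a suitable basis $R$ is an order in $M_2(Q(\I_0))$.

The letter $\Pp$ always denotes a height one prime of $\I$ containing $p$. The ring $\I_\Pp$ is a discrete valuation ring, with valuation $\ord_\Pp$, and its residue field is a finite extension of $\F_p((T))$. Let $\rho_\Pp$ be the semisimplified reduction of $\rho$ modulo $\Pp$.

\begin{definition}
Let $K$ be a quadratic field and let $\ell\mid N$ be a prime that does not split in $K$. Let $\overline I_\ell$ be the image of $\rho(I_\ell)$ in $\PGL_2$. If $\overline I_\ell$ is finite, let $\zeta_\ell$ be a root of unity whose order is the $p$-part of $|\overline I_\ell|$. Put
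\[
\gamma_\ell=\begin{cases}
(\ell+1)^2&\text{if $\overline I_\ell$ is infinite,}\\
\zeta_\ell+\zeta_\ell^{-1}-2&\text{if $\overline I_\ell$ is finite and $\tr\rho$ is not identically zero on $D_\ell\setminus G_K$,}\\
0&\text{otherwise.}
\end{cases}
\]
The \underline{local constant} $\gamma(F,K)$ is one of the $\gamma_\ell$ of smallest $p$-adic valuation. It is $0$ if there is no such $\ell$.
\end{definition}

\begin{theorem}\label{main}
Let $p>2$ and let $F$ be any non-CM Hida family.
\begin{enumerate}
\item The level $\lev$ is nonzero, and $\rho$ is $\I_0$-full.
\item For every $\Pp$, the representation $\rho_\Pp$ is absolutely irreducible, and
\[
\ord_\Pp\lev=\begin{cases}0&\text{if $\rho_\Pp$ is not induced from a quadratic field,}\\
\ord_\Pp\gamma(F,K)&\text{if $\rho_\Pp$ is induced from the quadratic field $K$.}\end{cases}
\]
In the second case $K$ is imaginary, $p$ splits in $K$, and $\gamma(F,K)$ is neither zero nor a unit.
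\item Let $B$ be $A$ or any $\Lambda$-subalgebra of $\I$. If $\im\rho$ contains a conjugate of $\Gamma_B(\Aa)$, then $\ord_\Pp\Aa\geq\ord_\Pp\lev$ for every $\Pp$. If $\Lambda\subseteq A$, then for $B=A$ there is such an $\Aa$ with equality for every $\Pp$.
\end{enumerate}
\end{theorem}

The inclusion $\Lambda\subseteq A$ is needed only to pass from $R$ to $M_2(A)$ without loss, and we do not know whether it can be dropped there. It holds if the ratio of the two diagonal characters of $\rho|_{D_p}$ takes residually a value in $\F_p^\times\setminus\{\pm1\}$. Indeed, if $\omega\in\Z_p$ is the Teichm\"uller lift of that value, then $A$ contains $t+t^{-1}$ and $\omega t+\omega^{-1}t^{-1}$, and hence $t$.

For a height one prime $\mathfrak Q$ of $\I$, let $\rho_{\mathfrak Q}$ be the reduction of $\rho$ modulo $\mathfrak Q$, and let $R_{\mathfrak Q}$ be the corresponding image of $R$. Let $R_{\mathfrak Q}^1$ be its group of elements of determinant one.

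\begin{corollary}\label{cor}
Suppose that no prime $\ell\mid N$ satisfies $\ell\equiv\pm1\bmod p$. Then no $\rho_\Pp$ is induced. Whenever no $\rho_\Pp$ is induced, the following hold.
\begin{enumerate}
\item Each $R_\Pp$ is an order in a quaternion algebra over the local field $Q(A/\Pp\cap A)$, and $\im\rho_\Pp$ contains an open subgroup of $R^1_\Pp$.
\item The index of $\im\rho_{\mathfrak Q}\cap R^1_{\mathfrak Q}$ in $R^1_{\mathfrak Q}$ is bounded as $\mathfrak Q$ runs over the arithmetic primes, of all weights, whose wild character has sufficiently large order.
\end{enumerate}
\end{corollary}

Every value allowed by Theorem \ref{main} does occur.

\begin{theorem}\label{examples}
Let $p>2$. Let $\gamma$ be $p^{2m}$ with $m\geq1$, or $\zeta+\zeta^{-1}-2$ with $\zeta\neq1$ a $p$-power root of unity. There are a non-CM Hida family and a prime $\Pp$ with $\ord_\Pp\lev=\ord_\Pp\gamma$.
\end{theorem}

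The arithmetic input for Theorem \ref{main} is a vanishing theorem that does not involve $F$. Let $K$ be an imaginary quadratic field in which $p$ splits, and let $k$ be a local field of characteristic $p$. Let $\Psi:G_K\to k^\times$ be a continuous, finitely ramified character of infinite order such that $\Psi(g^2)=1$ for all $g\in G_\Q\setminus G_K$. Call $\ell$ a \emph{Kolyvagin prime} if $\ell$ is inert in $K$, $\ell\equiv-1\bmod p$, and $\Psi$ is unramified at $\ell$. Then $\Psi$ is trivial on $G_{K_\ell}$, so $H^1(K_\ell,k(\Psi))=\Hom(K_\ell^\times,k)$. Adapting a term of Mazur and Rubin \cite{MR}, we call a class \emph{transverse} at $\ell$ if the corresponding homomorphism kills $\ell\in K_\ell^\times$.

\begin{theorem}\label{selmer}
Let $\bc\in H^1(K,k(\Psi))$ be a finitely ramified class that is locally trivial at one of the two primes above $p$. Suppose that every prime not above $p$ at which $\bc$ ramifies is a Kolyvagin prime at which $\bc$ is transverse. Then $\bc=0$.
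\end{theorem}

Without transverse conditions this is the vanishing of an algebraic anticyclotomic $\mu$-invariant, of the kind that \cite{H13} obtains from the main conjecture. Our proof does not use the main conjecture.

In section \ref{kolyvagin} we prove Theorem \ref{selmer} by Kolyvagin's method \cite{Ko}, assuming that the derived classes are nonzero at $p$. That assumption is verified in section \ref{nonzero}, using an independence theorem of Hida \cite{H10}. In section \ref{pink} we use Pink's Lie algebra, as do \cite{H15} and \cite{La}, to show that the level contains an ideal of traces up to a factor prime to $p$. In section \ref{modP} we compute this ideal at each $\Pp$ and show that the bound is attained. The pieces are assembled in section \ref{proof}. Theorem \ref{examples} is proved in the Appendix.

\section{Vanishing of Selmer groups via Kolyvagin derivatives}\label{kolyvagin}
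Let $K$, $k$ and $\Psi$ be as in Theorem \ref{selmer}. Put $V=k(\Psi)$ and $V^*=k(\Psi^{-1})(1)$. Local duality, the local Euler characteristic formula and global reciprocity hold for these modules, by passage to the limit from finite coefficients.

Write $\OK_m$ for the order of conductor $m$ in $K$, and $K[m]$ for its ring class field. The transfer sends $g\notin G_K$ to $g^2$, so $\Psi$ is trivial on the ideles of $\Q$. Let $f$ be the least integer prime to $p$ such that $\Psi$ factors through $\cG=\Gal(K[fp^\infty]/K)$. We have $\cG\cong\Delta\times\Z_p$ with $\Delta$ finite.

Inert primes not dividing $f$ split completely in $K[fp^\infty]/K$. A prime of $K$ that is split over $\Q$ has open decomposition group in $\cG$, so $\Psi$ has infinite order there. At primes dividing $f$ the character $\Psi$ is ramified. At both of these last two kinds of primes $V$ and $V^*$ have no invariants, and therefore
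\begin{equation}\label{localdims}
H^1(K_v,V)=0\ \text{ if $v\nmid p$ is split or $v\mid f$},\qquad \dim_kH^1(K_v,V^*)=1\ \text{ if }v\mid p.
\end{equation}

Choose a prime $q\equiv1\bmod12$, not dividing $fp$, that splits in $K$, and a prime $\q$ above it. With $\eta$ the Dedekind function, put
\[
u(\tau)=\bigl(\eta(q\tau)/\eta(\tau)\bigr)^4.
\]
This is the square of a unit on $Y_0(q)$ over $\Z[1/q]$. For a prime $\ell\neq q$ we have $\prod_{x'\in T_\ell x}u(x')=u(x)^{\ell+1}$. Indeed, the product formula gives this identity for $u^{1/2}$ up to a root of unity, and that root of unity is rational.

For $m$ prime to $q$, let $x(m)\in Y_0(q)(K[m])$ be the Heegner point $\C/\OK_m\to\C/(\q\cap\OK_m)^{-1}$. Let $n$ be a squarefree product of Kolyvagin primes. For $m\geq1$ put $K_m(n)=K[fnp^m]$, $K_m=K_m(1)$, and
\[
y_m(n)=u(x(fnp^m))/u(x(fnp^{m-1}))\in K_m(n)^\times.
\]
These elements are units away from $q$. The group $G_n=\Gal(K_m(n)/K_m)$ is independent of $m$. It is the product of its inertia groups $G_\ell$ for $\ell\mid n$, and $G_\ell$ is cyclic of order $\ell+1$.

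The trace of $x(fnp^{m+1})$ to $K_m(n)$ is $T_px(fnp^m)-x(fnp^{m-1})$. Hence $y(n)=(y_m(n))_m$ lies in the inverse limit $\mathcal U(n)$ of the groups $K_m(n)^\times$ under the norm. For $\ell\mid n$, the usual trace and congruence relations for Heegner points (see \cite[Proposition 3.7]{Gr}) give
\begin{equation}\label{euler}
\prod_{\sigma\in G_\ell}\sigma y_m(n)=y_m(n/\ell)^{\ell+1},\qquad y_m(n)\equiv y_m(n/\ell)^\ell\ \text{ modulo every prime above }\ell.
\end{equation}
The group $\mathcal U(n)$ has no $p$-torsion, since a $p$-th root of unity in $K_{m+1}(n)$ lies in $K_m(n)$ and has norm $1$.

Fix generators $\sigma_\ell$ of $G_\ell$, and put $\mathbf D_\ell=\sum_{i=0}^\ell i\sigma_\ell^i$ and $\mathbf D_n=\prod_{\ell\mid n}\mathbf D_\ell$. In additive notation, \eqref{euler} gives
\begin{equation}\label{telescope}
(\sigma_\ell-1)\mathbf D_ny(n)=(\ell+1)\mathbf D_{n/\ell}\bigl(y(n)-y(n/\ell)\bigr).
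\end{equation}
So for $\sigma\in G_n$ there is a unique $b_\sigma\in\mathcal U(n)$ with $(\sigma-1)\mathbf D_ny(n)=pb_\sigma$, and $\sigma\mapsto b_\sigma$ is a cocycle. By Hilbert's Theorem 90 there is $\beta_m\in K_m(n)^\times$ with $b_{\sigma,m}=\sigma\beta_m/\beta_m$. The elements
\[
\kappa_m(n)=\mathbf D_ny_m(n)/\beta_m^p\in K_m^\times/K_m^{\times p}
\]
are well defined and norm compatible. By Kummer theory and Shapiro's lemma they define a class in $H^1(K,\F_p[[\cG]](1))$, where $g\in G_K$ acts on $\F_p[[\cG]]$ as multiplication by $g^{-1}$. Let $\kappa(n)\in H^1(K,V^*)$ be its image under $\Psi:\F_p[[\cG]]\to k$. At a Kolyvagin prime $\ell$ we have $H^1(K_\ell,V^*)=K_\ell^\times\otimes k$.

\begin{lemma}\label{localkappa}
The class $\kappa(n)$ is unramified outside $fnpq$. If $\ell\mid n$, then $\loc_\ell\kappa(n)\in\ell\otimes k$, and $\loc_\ell\kappa(n)=0$ if and only if $\loc_\ell\kappa(n/\ell)=0$.
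\end{lemma}

\begin{proof}
Outside $fnpq$ the extension $K_m(n)/K$ is unramified and $y_m(n)$ is a unit. This gives the first assertion.

Let $\lambda$ be a prime of $K_m(n)$ above $\ell\mid n$. The completion of $K_m(n/\ell)$ at $\lambda$ is $K_\ell$. The completion $L$ of $K_m(n)$ is a totally ramified cyclic extension of $K_\ell$ of degree $\ell+1$, from which $\ell$ is a norm. Since $\mu_p\subset K_\ell$, its subextension of degree $p$ is $K_\ell(\ell^{1/p})$. The operator $\mathbf D_\ell$ acts on the residue field as the power $\ell(\ell+1)/2$, which is divisible by $p$. So $\kappa_m(n)$ is a $p$-th power in $L$, and its class in $K_\ell^\times/K_\ell^{\times p}$ is a power of $\ell$.

Let $\varpi$ be a uniformizer of $L$ and let $\zeta\in\OK_K/\ell$ be the residue of $\sigma_\ell\varpi/\varpi$. It has order $\ell+1$ and does not depend on $m$ or $\lambda$. Let $v$ be the valuation of $\kappa_m(n)$ in $K_\ell$. Then $\beta_m$ has valuation $-v(\ell+1)/p$ in $L$, so \eqref{euler} and \eqref{telescope} give
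\[
\zeta^{-v(\ell+1)/p}\equiv\sigma_\ell\beta_m/\beta_m\equiv\bigl(\mathbf D_{n/\ell}y_m(n/\ell)\bigr)^{(\ell^2-1)/p}\pmod\lambda.
\]
The unit $\mathbf D_{n/\ell}y_m(n/\ell)$ represents $\kappa_m(n/\ell)$ in $K_\ell^\times/K_\ell^{\times p}$. Thus $v\bmod p$ is the image of $\kappa_m(n/\ell)$ under an isomorphism $\OK_{K_\ell}^\times\otimes\F_p\cong\F_p$ that is independent of $m$ and $\lambda$. Passing to the limit and applying $\Psi$ proves the lemma.
\end{proof}

The proof of the next result is postponed to section \ref{nonzero}.

\begin{theorem}\label{nonvanishing}
For every $n$ and each prime $\p\mid p$ of $K$, we have $\loc_\p\kappa(n)\neq0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{selmer}]
Say $\bc$ is trivial at $\overline\p$. Let $n$ be the product of the Kolyvagin primes at which $\bc$ ramifies, and let $\ell\nmid n$ be another Kolyvagin prime. By \eqref{localdims} and Theorem \ref{nonvanishing}, there is $a\in k$ such that $\kappa'=\kappa(n\ell)-a\kappa(n)$ is trivial at $\p$.

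Consider the local pairings of $\bc$ with $\kappa'$. They vanish at $\p$ and $\overline\p$. They vanish at the primes dividing $fq$ by \eqref{localdims}, and at the primes dividing $n$ by transversality and Lemma \ref{localkappa}. At every other prime except $\ell$ both classes are unramified. By reciprocity the pairing at $\ell$ vanishes too. As $\bc$ and $\kappa(n)$ are unramified at $\ell$, Lemma \ref{localkappa} shows that
\begin{equation}\label{either}
\loc_\ell\bc=0\quad\text{or}\quad\loc_\ell\kappa(n)=0.
\end{equation}

Represent $\bc$ and $\kappa=\kappa(n)$ by cocycles, and let $\tau$ be a complex conjugation. For $g\in\tau G_{K(\mu_p)}$ the element $g^2$ acts trivially on $V$ and $V^*$. Almost every prime with a Frobenius element in this coset is a Kolyvagin prime. So \eqref{either} and the Chebotarev density theorem give $\bc(g^2)\kappa(g^2)=0$ on the whole coset. Let $G'=\ker\Psi\cap G_{K(\mu_p)}$. Taking $g=\tau h$ we get
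\[
\bigl(\bc(\tau h\tau)+\bc(h)\bigr)\bigl(\kappa(\tau h\tau)+\kappa(h)\bigr)=0\qquad(h\in G').
\]
Both factors are homomorphisms on $G'$. A group is not the union of two proper subgroups, so one factor vanishes identically. Under conjugation by $G_K$, the two summands of that factor transform by characters whose ratio is $\Psi^{\pm2}\neq1$. Hence $\bc|_{G'}=0$ or $\kappa|_{G'}=0$. Restriction to $G'$ is injective on cohomology, because the abelian group $G_K/G'$ acts on $V$ and on $V^*$ by nontrivial characters. Since $\kappa\neq0$, we conclude that $\bc=0$.
\end{proof}

\section{Reduction to an ideal of traces}\label{pink}
We return to $F$. Let
\[
\Pi=\{\pm\rho(g)/\sqrt{\det\rho(g)}:g\in G_\Q\}.
\]
This is a compact subgroup of $\SL_2(Q(\I))$, and its closed commutator subgroup lies in $\im\rho$. Choose a basis in which $\rho|_{D_p}$ is upper triangular and $\Pi$ contains
\[
J=\mat s00{s^{-1}},\qquad s=t^{p/2}\in1+\m_\Lambda.
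\]
The use of such an element to produce a module structure goes back to Hida \cite{H15}.

Put $\xi=s+s^{-1}-2$ and $\Lambda_0=\Z_p[[\xi]]$. Since $A$ contains $(\xi+2)^2$ and $p$ is odd, we have $\Lambda_0\subseteq A$. The ring $\I$ is finite over $\Lambda_0$. Hence $A$ and $R\subseteq\End_\I(M)$ are finite $\Lambda_0$-modules, all of whose submodules are closed. For a $\Lambda_0$-module $X$, let $X_{(p)}$ be its localization at the prime $p\Lambda_0$. Every $\Pp$ lies over this prime, and $(s-s^{-1})^2=\xi(\xi+4)$ does not belong to it.

Write $H=\mat100{-1}$, $E_+=\mat0100$ and $E_-=\mat0010$. Put $\Theta(x)=x-\frac12\tr x$ and $h=\Theta(J)=\frac12(s-s^{-1})H$. For $x\in\Pi$ let $X_x=\Theta(x^2)=\tr(x)\Theta(x)$. Let $R^0$ be the Lie algebra over $A$ generated by the $X_x$.

\begin{lemma}\label{R}
We have $\tr(R^0R^0)\subseteq A$ and $R=A\oplus R^0$. There is a largest ideal $\lev$ with $\Gamma_R(\lev)\subseteq\im\rho$.
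\end{lemma}

\begin{proof}
On matrices of trace zero one has
\begin{equation}\label{adX}
\ad X_x=\Ad x-\Ad x^{-1}.
\end{equation}
So for $X,Y\in R^0$ the operator $\ad X\ad Y$ is an $A$-linear combination of elements of $\Ad\Pi$. Its trace $4\tr(XY)$ therefore lies in $A$. Since $2XY=\tr(XY)+[X,Y]$, the module $A\oplus R^0$ is a ring, and this ring is $R$.

For a proper ideal $\Aa$ it follows that $\Gamma_R(\Aa)=\{\sqrt{1+X^2}+X:X\in\Aa R^0\}$. Here $X^2$ is a scalar, and the root is given by the binomial series. If $X\in\Aa R^0$ and $Y\in\Aa'R^0$, then the elements attached to $X+Y$ and to $X$ are congruent modulo $\Aa'R$. Hence $\Gamma_R(\Aa+\Aa')=\Gamma_R(\Aa)\Gamma_R(\Aa')$. As $A$ is noetherian, $\lev$ exists.
\end{proof}

\begin{theorem}[Pink \cite{Pi}]\label{Pink}
Let $B$ be a complete local noetherian ring with finite residue field of characteristic $p>2$, and let $G\subseteq\SL_2(B)$ be a closed pro-$p$ subgroup. Let $L$ be the closed additive group generated by $\Theta(G)$. Let $L_2$ and $C$ be the closed additive groups generated by $[L,L]$ and by $\tr(LL)$. Then $L_2\subseteq L$ and $CL\subseteq L$, and the closed commutator subgroup of $G$ is
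\[
\{x\in\SL_2(B):\Theta(x)\in L_2,\ \tr x-2\in C\}.
\]
\end{theorem}

The module $M$ need not be free, so we enlarge the ring before applying this theorem. Over a valuation ring of $Q(\I)$ dominating $\I$, two of the generators of $M$ form a basis of the span of $M$. Adjoin to $\I$ the coordinates of the remaining generators, and let $B$ be the completion of the resulting ring at a maximal ideal containing $\m_\I$. Then $B$ has finite residue field, and $\Pi$ embeds continuously in $\SL_2(B)$.

Let $G$ be the kernel of reduction modulo $\m_B$ on $\Pi$. It is a normal pro-$p$ subgroup. It contains $J$, which is the $p$-th power of a residually unipotent element. Define $L$, $L_2$ and $C$ from this $G$. Every element of $G$ is a square, so $L\subseteq R^0$. The identity $\tr(J)\Theta(x)=\Theta(Jx)+\Theta(J^{-1}x)$ shows that $L$ and $L_2$ are $\Lambda_0$-modules. Both are stable under $\Ad\Pi$. Finally, $C$ is closed under multiplication, so Theorem \ref{Pink} gives
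\begin{equation}\label{inimage}
\sqrt{1+X^2}+X\in\im\rho\qquad\text{for all }X\in L_2\text{ with }X^2\in\m_A.
\end{equation}

Let $\pi$ be the projection of a trace zero matrix to its off-diagonal part, so that $(\ad h)^2=(s-s^{-1})^2\pi$. Put $\cN=\pi(L_{(p)})$. Then $\cN\subseteq(L_2)_{(p)}$, and $\ad h$ is bijective on $\cN$. Let $\jj\subseteq A_{(p)}$ be the additive group generated by $\tr(\cN\cN)$.

\begin{proposition}\label{module}
The group $\cN$ is an $A_{(p)}$-module and equals $\pi(R^0_{(p)})$. Thus $\jj$ is an ideal. Moreover
\[
\jj R^0_{(p)}\subseteq\jj h+\cN\subseteq(L_2)_{(p)},\qquad\text{and}\qquad\jj\subseteq\lev_{(p)}.
\]
\end{proposition}

\begin{proof}
Let $x=\mat abcd\in\Pi$. The element
\[
\tr(hxhx^{-1})=\tfrac12(s-s^{-1})^2(2ad-1)
\]
lies in $C$, so multiplication by the product $a\cdot d$ preserves $\cN$. The operator $\Phi=\pi\circ(\Ad x+\Ad x^{-1})$ also preserves $\cN$. Its matrix in the basis $E_+,E_-$ has both diagonal entries equal to $a^2+d^2$. Hence $\Phi\circ\ad h+\ad h\circ\Phi=2(a^2+d^2)\ad h$ on $\cN$, and $a^2+d^2$ preserves $\cN$. So $(\tr x)^2$ preserves $\cN$. These elements generate $A$ over $\Lambda_0$, which proves the first assertion.

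If $X$ is an iterated bracket of elements $X_x$, then $[X,h]\in L$ by \eqref{adX}, so $\pi(X)\in\cN$. Hence $\cN=\pi(R^0_{(p)})$. The diagonal part of any $X$ is $\tr(Xh)h/\tr(h^2)$, and $\tr(h^2)$ is a unit of $(\Lambda_0)_{(p)}$. By Lemma \ref{R} we get $R^0_{(p)}=A_{(p)}h\oplus\cN$. For $Y,Z\in\cN$ we have $[Y,Z]=\tr([h,Y]Z)h/\tr(h^2)$, so these brackets generate $\jj h$. This proves the first two inclusions.

There is therefore an element $\theta\in\xi\Lambda_0\setminus p\Lambda_0$ such that $\Aa=\theta(\jj\cap A)$ satisfies $\Aa R^0\subseteq L_2$. By \eqref{inimage} we have $\Aa\subseteq\lev$.
\end{proof}

\section{The image modulo a prime above $p$}\label{modP}
Fix $\Pp$. Put $\OK=\I_\Pp$ and $\ord=\ord_\Pp$. Let $\varpi$ be a uniformizer and $k$ the residue field. The eigenvalues of $J$ are distinct in $k$. After rescaling the basis vectors we may therefore assume that
\[
\rho(g)=\mat{a_g}{b_g}{c_g}{d_g}\in\GL_2(\OK).
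\]
Since $\OK\cN$ is stable under $\ad h$, it equals $\bb E_+\oplus\cc E_-$ for ideals $\bb,\cc$ of $\OK$, and $\jj\OK=\bb\cc$. Applying Proposition \ref{module} to $X_x$ and $X_{Jx}$ gives
\begin{equation}\label{entries}
a_gb_g,\ d_gb_g\in\bb,\qquad a_gc_g,\ d_gc_g\in\cc\qquad(g\in G_\Q).
\end{equation}

The first step is Ribet's lattice argument \cite{R76}. The link with the cyclotomic $\mu$-invariant appears in \cite{H13}.

\begin{proposition}\label{irreducible}
The representation $\rho_\Pp$ is absolutely irreducible. If it is not induced from a quadratic field, then $\bb=\cc=\OK$.
\end{proposition}

\begin{proof}
A line stable under the reduction of $\rho$ is an eigenline of $J$. If there is one, then all products $b_gc_{g'}$ lie in $\varpi\OK$. Rescale the basis so that the $c_g$ generate $\OK$. The reduction is then lower triangular, and $g\mapsto c_g/a_g\bmod\varpi$ is a nonzero cocycle with values in $k(\psi)$, where $\psi=d/a\bmod\varpi$. It vanishes on $D_p$, where $\psi$ has infinite order, so it is not a coboundary.

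The field $L_\infty$ cut out by $\psi$ is the cyclotomic $\Z_p$-extension of an abelian number field. For $\ell\neq p$ the character $\psi|_{D_\ell}$ has infinite order, so $H^1(\Q_\ell,k(\psi))=0$. Also $H^1(L_\infty/\Q,k(\psi))=0$. Thus the cocycle restricts to a nonzero, everywhere unramified homomorphism $G_{L_\infty}\to k$. Its image is stable under multiplication by the values of $\psi$, so it is an infinite group of exponent $p$. This contradicts the theorem of Ferrero and Washington \cite{FW} that the $\mu$-invariant of $L_\infty$ is zero.

Now suppose that $\bb\neq\OK$. By \eqref{entries}, each $\rho_\Pp(g)$ is lower triangular or antidiagonal. By irreducibility one of them is antidiagonal. Conjugating by it shows that the lower triangular ones are diagonal, so $\rho_\Pp$ is induced. The same argument applies to $\cc$.
\end{proof}

For the rest of this section suppose that $\rho_\Pp$ is induced from a quadratic field $K$. Since $J$ is a square in $\Pi$, the two lines stable under $G_K$ are its eigenlines. So $\rho_\Pp$ is diagonal on $G_K$ and antidiagonal elsewhere. In particular $D_p\subseteq G_K$, and $p$ splits in $K$.

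The character $\Psi=d/a\bmod\varpi$ of $G_K$ has infinite order, and $\Psi(g^2)=1$ for $g\notin G_K$. Hence $K$ has a $\Z_p$-extension on whose Galois group $\Gal(K/\Q)$ acts by $-1$. So $K$ is imaginary, and we are in the setting of Theorem \ref{selmer}. Let
\[
e=\min\{\ord c_g:g\in G_K\}.
\]

\begin{lemma}\label{depth}
The ideal $\varpi^e\OK$ is generated by the $b_g$ with $g\in G_K$. It is also generated by the $a_w$ and $d_w$ with $w\notin G_K$. We have $1\leq e<\infty$ and $\bb=\cc=\varpi^e\OK$.
\end{lemma}

\begin{proof}
Let $I$ be the ideal generated by the $a_w$ and $d_w$ with $w\notin G_K$. Replacing $w$ by $w^{-1}$ shows that either family alone generates $I$. For such $w$ the entries $b_w$ and $c_w$ are units. For $g\in G_K$, the identities $a_{gw}=a_ga_w+b_gc_w$ and $d_{gw}=c_gb_w+d_gd_w$ show that $b_g,c_g\in I$. Conversely, the off-diagonal entries of $\rho(w)J\rho(w)^{-1}$ are unit multiples of $a_w$ and $d_w$. This proves the first two assertions.

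The ideal $I$ is proper, and it is nonzero because $F$ does not have CM. By \eqref{entries} it is contained in $\bb$ and in $\cc$. The reverse inclusions hold because $R$ is generated by scalar multiples of elements of $\rho(G_K)$.
\end{proof}

\begin{proposition}\label{localglobal}
We have $2e=\ord\gamma(F,K)$. Moreover, some prime $\ell\mid N$ satisfies $\ell\equiv\pm1\bmod p$.
\end{proposition}

\begin{proof}
For $g\in G_K$ put $\bc(g)=\varpi^{-e}c_g/a_g\bmod\varpi$. This is a nonzero continuous cocycle with values in $k(\Psi)$. It vanishes on $D_p$, where $\Psi\neq1$, so its class is nonzero. The class is unramified outside $Np$, and it is trivial at split primes other than $p$ by \eqref{localdims}.

Let $\ell\mid N$ be nonsplit. Say that $\bc$ is \emph{good} at $\ell$ if it is unramified there, or if $\ell$ is a Kolyvagin prime at which $\bc$ is transverse. We prove the following claim.
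\begin{equation}\label{claim}
\text{We have $2e\leq\ord\gamma_\ell$. If $\bc$ is not good at $\ell$, then equality holds and $\ell\equiv\pm1\bmod p$.}
\end{equation}
By Theorem \ref{selmer}, the class $\bc$ fails to be good at some $\ell$. So \eqref{claim} implies the proposition.

We begin with a criterion. Suppose that $\ell$ is inert and $\ell\equiv-1\bmod p$. Let $g_\ell\in D_\ell$ correspond to $\ell\in\Q_\ell^\times$ under local reciprocity. Its transfer $g_\ell^2$ corresponds to $\ell\in K_\ell^\times$, and $c_{g_\ell^2}=c_{g_\ell}\tr\rho(g_\ell)$. Hence
\begin{equation}\label{criterion}
\ord\tr\rho(g_\ell)>e\quad\Longrightarrow\quad\bc\text{ is good at }\ell.
\end{equation}
(If $\Psi$ is ramified at $\ell$, then $\bc$ is good at $\ell$ by \eqref{localdims}.)

\emph{Case 1: $\overline I_\ell$ is infinite.} By Grothendieck's monodromy theorem, the two eigenvalues of an element of $\rho(I_\ell)$ are equal, and those of a Frobenius element have ratio $\ell$. Elements outside $G_K$ have trace divisible by $\varpi^e$. So $I_\ell\subseteq G_K$, the prime $\ell$ is inert, and
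\[
e\leq\ord\tr\rho(g_\ell)=\ord(\ell+1).
\]
In particular $\ell\equiv-1\bmod p$, and \eqref{claim} follows from \eqref{criterion}.

\emph{Case 2: $\overline I_\ell$ is finite of order prime to $p$.} Here $\gamma_\ell=0$. The cocycle $\bc$ factors through the projective image of $\rho$, so its class is unramified at $\ell$.

\emph{Case 3: $\overline I_\ell$ is finite of order divisible by $p$.} The kernel of reduction on $\overline I_\ell$ is a $p$-group. The image of reduction has order prime to $p$, since $k^\times$ has no $p$-torsion. So $\overline I_\ell$ has a unique Sylow $p$-subgroup. It is cyclic, being a subgroup of odd order of $\PGL_2$ in characteristic zero. Let $\sigma\in I_\ell$ map to a generator. Then $\sigma\in G_K$. Let $X$ be the trace zero part of an element of $\Pi$ above $\sigma$. For a suitable choice of $\zeta_\ell$ we have
\[
4X^2=\zeta_\ell+\zeta_\ell^{-1}-2\neq0.
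\]
The group $D_\ell$ normalizes the Sylow subgroup, so it acts on $X$ by a character $\nu:D_\ell\to\{\pm1\}$. The Sylow subgroup injects into the tame quotient of $\overline I_\ell$. Hence $I_\ell$ centralizes it, and Frobenius acts on it by the $\ell$-th power. So $\nu$ is unramified, and its value at Frobenius is congruent to $\ell$ modulo $p$. In particular $\ell\equiv\pm1\bmod p$.

Suppose first that $\nu=-1$ on $D_\ell\setminus G_K$. Then $\ell$ is inert and $\ell\equiv-1\bmod p$. A matrix that anticommutes with $X$ has trace zero. So $\gamma_\ell=0$, and $\bc$ is good at $\ell$ by \eqref{criterion}.

Otherwise some $w\in D_\ell\setminus G_K$ has $\nu(w)=1$. Then $\rho(w)$ and $\rho(\sigma)$ commute, so $\rho(w)$ and $\rho(w\sigma)$ cannot both have trace zero. Thus $\gamma_\ell=4X^2$. The matrix $Y=\Theta(\rho(w))$ is antidiagonal and invertible modulo $\varpi$, and it commutes with $X$. So $X=\alpha Y$ with $2\ord\alpha=\ord\gamma_\ell$. Comparing lower left entries gives
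\[
2e\leq2\ord c_\sigma=\ord\gamma_\ell.
\]
If the inequality is strict, then $\bc(\sigma)=0$. In that case $\bc$ vanishes on the Sylow $p$-subgroup of $\overline I_\ell$, so its class is unramified. This proves \eqref{claim}.
\end{proof}

The next lemma shows that the bound in Proposition \ref{module} cannot be improved at $\Pp$.

\begin{lemma}\label{sharp}
Let $B$ be a $\Lambda_0$-subalgebra of $\I$. Let $Y\in M_2(Q(\I))$ have trace zero, with $Y^2\in\m_B$. Suppose that $x_\lambda=\sqrt{1+\lambda^2Y^2}+\lambda Y$ lies in $\im\rho$ for all $\lambda\in B$. Then $\ord\tr(HY)\geq2e$.
\end{lemma}

\begin{proof}
We have $x_\lambda x_\mu=x_\nu$ with $\nu=\lambda\sqrt{1+\mu^2Y^2}+\mu\sqrt{1+\lambda^2Y^2}$. So for every ideal $I$ of $B$, the set $U(I)=\{x_\lambda:\lambda\in I\}$ is a pro-$p$ group. In particular $U(B)\subseteq\rho(G_K)$.

By Lemma \ref{depth}, the upper left entry modulo $\varpi^{2e}$ is a character $\alpha$ of $\rho(G_K)$. Its kernel is closed, and it is unramified outside $Np$. By class field theory its image is a topologically finitely generated abelian profinite group. The elementary abelian subquotients of such a group have bounded rank.

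Suppose that $\ord\tr(HY)<2e$, and put $P=\Pp\cap B$. Since $\alpha(x_\lambda)-\alpha(x_\lambda)^{-1}=\lambda\tr(HY)$, the kernel of $\alpha$ on $U(B)$ lies in $U(P)$. So the image of $\alpha$ has the subquotients
\[
U(\xi^nB+P)/U(\xi^{2n}B+P)\cong\xi^n(B/P)/\xi^{2n}(B/P).
\]
These are elementary abelian of rank at least $n$, for every $n$. This is a contradiction.
\end{proof}

\section{Proof of Main Theorem}\label{proof}
It remains to compare $A$ and $R$ with the rings that occur in \cite{La}. As in that paper, we use Zhao's theorem \cite{Zh} that $\rho|_{D_p}$ is indecomposable when $F$ does not have CM. The relation between adjoint traces and conjugate self-twists is taken from \cite{CLM}.

\begin{proposition}\label{fields}
We have $Q(A)=Q(\I_0)$. In a suitable basis, $Q(A)R=M_2(Q(A))$.
\end{proposition}

\begin{proof}
The ideals $\bb$ and $\cc$ of section \ref{modP} are nonzero, so $R$ spans $M_2(Q(\I))$. Its traces lie in $A$, so $Q(A)R$ is a quaternion algebra over $Q(A)$.

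The group $\rho(D_p)$ contains an element with distinct eigenvalues, so by Zhao's theorem it is not abelian. Commutators are products of squares. Hence $R$ contains a nonzero strictly upper triangular matrix $Z$. The quaternion algebra is therefore split, and the Skolem--Noether theorem provides the basis. Moreover $JZJ^{-1}=s^2Z$, so $t^p\in Q(A)$. The same argument, applied to the element of $\Pi$ with eigenvalues $t^{\pm1/2}$, gives $t\in Q(A)$. As $\Lambda=\Lambda_0[t]$, we get $\Lambda\subseteq Q(A)$.

Conjugate self-twists fix adjoint traces, so $A\subseteq\I_0$. Conversely, let $\sigma$ be an embedding of $Q(\I)$ in its algebraic closure over $Q(A)$. It is $\Lambda$-linear, hence continuous on $\I$. The semisimple representations $\Ad\rho^\sigma$ and $\Ad\rho$ have the same trace, so $\rho^\sigma\cong\rho\otimes\eta$ for a character $\eta$ \cite[Appendix]{CLM}. Near the identity $\eta=\sigma(\tr\rho)/\tr\rho$, so $\eta$ is continuous.

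Write $\chi^\sigma=\chi^a$ with $a$ odd. Taking determinants gives $\eta^2=\chi^{a-1}$, so $\eta$ is a power of $\chi$ times a character of order at most two. Hence $\sigma$ preserves $Q(\I')$ and restricts to a conjugate self-twist. It therefore fixes $\I_0$, and we conclude that $\I_0\subseteq Q(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with part 2. Proposition \ref{module} gives $\ord_\Pp\lev\leq\ord_\Pp\jj$. If $\rho_\Pp$ is not induced, then $\ord_\Pp\jj=0$ by Proposition \ref{irreducible}. If $\rho_\Pp$ is induced from $K$, then Lemma \ref{depth} and Proposition \ref{localglobal} give
\[
\ord_\Pp\jj=2e=\ord_\Pp\gamma(F,K),\qquad 0<2e<\infty.
\]
In this case let $\alpha\in\lev$. Lemma \ref{sharp}, with $B=A$ and $Y=\xi\alpha h$, gives $\ord_\Pp\alpha\geq2e$. This proves part 2, and it shows that $\lev\neq0$.

In the basis of Proposition \ref{fields}, there is a nonzero $\alpha\in A$ with $\alpha M_2(\I_0)\subseteq\lev R$. Then $\Gamma_{\I_0}(\alpha\I_0)\subseteq\im\rho$. This proves part 1.

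For the inequality in part 3 we may assume that $\rho_\Pp$ is induced. Let $H',E_+',E_-'$ be the conjugates of $H,E_+,E_-$ by the matrix that carries $\Gamma_B(\Aa)$ into $\im\rho$. Let $\alpha\in\Aa$. Lemma \ref{sharp} applies to $\xi\alpha H'$ and to $\xi\alpha E'_\pm$. Since
\[
2=\tr(H^2)=\tfrac12\tr(HH')^2+2\tr(HE'_+)\tr(HE'_-),
\]
we get $\ord_\Pp\alpha^2\geq4e$, as required.

Finally suppose that $\Lambda\subseteq A$. Then $H\in A_{(p)}h$, and $\cN=\cN_+E_+\oplus\cN_-E_-$ for $A_{(p)}$-modules $\cN_\pm$ with $\cN_+\cN_-=\jj$. Choose $b\in\cN_+$ whose valuation is minimal at every $\Pp$. This is possible because $\cN_+/p\cN_+$ is a vector space over the infinite field $\F_p((\xi))$, and we need only avoid finitely many proper subspaces.

The ideal $\jj'=b\cN_-\subseteq\jj$ has the same order as $\jj$ at every $\Pp$. By Proposition \ref{module}, it multiplies each of $H$, $bE_+$ and $b^{-1}E_-$ into $(L_2)_{(p)}$. Take $\Aa=\theta(\jj'\cap A)$ for a suitable $\theta\in\xi\Lambda_0\setminus p\Lambda_0$. By \eqref{inimage}, the conjugate of $\Gamma_A(\Aa)$ by $\mat b001$ lies in $\im\rho$.
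\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first assertion follows from Proposition \ref{localglobal}. If no $\rho_\Pp$ is induced, then $\lev_{(p)}=A_{(p)}$, so $\lev$ contains some $\theta\in\xi\Lambda_0\setminus p\Lambda_0$. The description of $\Gamma_R(\theta A)$ in the proof of Lemma \ref{R} shows that it maps onto $R^1_{\mathfrak Q}\cap(1+\theta R_{\mathfrak Q})$. This subgroup has index at most $|R_{\mathfrak Q}/\theta R_{\mathfrak Q}|$ in $R^1_{\mathfrak Q}$.

For $\mathfrak Q=\Pp$ this index is finite. The ring $R_\Pp$ has traces in $A/\Pp\cap A$, and it spans $M_2(k)$ by Proposition \ref{irreducible}. This proves part 1.

Now let $\mathfrak Q$ be arithmetic with wild character $\varepsilon$. Let $\lambda$ be the Weierstrass degree of $\theta$ in $\Lambda$, and suppose that $R$ has $r$ generators over $\Lambda_0$. For $\varepsilon\neq1$ the image of $T$ in $\Lambda/\mathfrak Q\cap\Lambda=\Z_p[\varepsilon]$ is a uniformizer. Once the degree of $\Z_p[\varepsilon]$ exceeds $\lambda$, we get
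\[
|R_{\mathfrak Q}/\theta R_{\mathfrak Q}|\leq|\Lambda_0/(\theta,\mathfrak Q\cap\Lambda_0)|^r\leq|\Z_p[\varepsilon]/\theta|^r=p^{\lambda r}.\qedhere
\]
\end{proof}

\section{Obtaining a nonzero class at $p$}\label{nonzero}
In this section we prove Theorem \ref{nonvanishing}, with the notation of section \ref{kolyvagin}. We follow the method that Hida \cite{H10} developed for the Katz $p$-adic $L$-function. The vanishing of $\loc_\p\kappa(n)$ would give a relation among Serre--Tate expansions of modular forms. Hida's theorem splits this relation into pieces, and we show that one piece has a nonzero Fourier coefficient. The subgroup $\Delta_0$ below plays the role of the genus subgroup in the work of Cornut \cite{Co} and Vatsal \cite{Va}.

Fix an embedding $\overline\Q\to\overline\Q_p$ inducing $\p$. Let $W=W(\Fb)$, with Frobenius automorphism $\Fr$. Let $E/W$ be the elliptic curve corresponding to $\C/\OK_K$. It is the canonical lift of its ordinary reduction. Fix isomorphisms $E[\p^\infty]\cong\mu_{p^\infty}$ and $E[\overline\p^\infty]\cong\Q_p/\Z_p$. They determine a Serre--Tate parameter $z$, and the universal deformation $\mathcal E$ of the reduction of $E$ is defined over $W[[z-1]]$ \cite{Ka}. Let $j(z)\in\Fb[[z-1]]$ be the reduction of its $j$-invariant. Put
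\[
U=\{\alpha/\overline\alpha:\alpha\in K^\times\text{ prime to }p\}\subset\OK_{K_\p}^\times=\Z_p^\times.
\]

\begin{theorem}[Hida {\cite[Theorem 3.20]{H10}}]\label{hida}
If $a_1,\dots,a_r\in\Z_p^\times$ are pairwise distinct modulo $U$, then $j(z^{a_1}),\dots,j(z^{a_r})$ are algebraically independent over $\Fb$.
\end{theorem}

Hida's formulation is that the translates under $z\mapsto z^{a_i}$ of the local ring at $E$ of the prime-to-$p$ modular tower over $\Fb$ are linearly disjoint. This local ring contains $j(z)$. We use the following consequence. If $w_1,\dots,w_r\in\Fb[[z-1]]$ are algebraic over $\Fb(j(z))$ and $\sum w_i(z^{a_i})=0$, then each $w_i$ is constant. Otherwise some $j(z^{a_i})$ would be algebraic over the field generated by the others.

Normalize the reciprocity map so that an idele of $K$ acts on CM points by multiplying lattices. Every element of $\Gal(K[fnp^\infty]/K)$ is represented by a pair $(s,a)$. Here $s$ is a finite idele away from $p$, and $a\in\Z_p^\times$ stands for $(a,1)\in K_\p^\times\times K_{\overline\p}^\times$. The class of $a$ modulo $U$ depends only on the image of the element in $\cG$, and any representative of this class can be used. We obtain a homomorphism
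\[
\mathbf a:\cG\to\Z_p^\times/U.
\]
Since $U$ is countable, every open subgroup of $\cG$ has infinite image under $\mathbf a$.

Let $S$ be the set of primes that divide $fn$ or ramify in $K$. For $\ell\in S$, let $\Delta_\ell$ be the torsion subgroup of $K_\ell^\times/\Q_\ell^\times\OK_{fn,\ell}^\times$, where $K_\ell=K\otimes\Q_\ell$. If $\ell\mid n$, then $\Delta_\ell=G_\ell$. The kernel of $\mathbf a$ is the image of $\bigoplus_{\ell\neq p}K_\ell^\times/\Q_\ell^\times\OK_{f,\ell}^\times$. This sum injects into $\cG$, because an element of $K$ with equal components at $\p$ and $\overline\p$ is rational. Hence
\[
\Delta_0:=\Delta\cap\ker\mathbf a=\prod_{\ell\in S,\ \ell\nmid n}\Delta_\ell.
\]

The lattices $s\OK_{fn}\subset s(\q\cap\OK_{fn})^{-1}$ agree with $\OK_K$ at $p$. They therefore define a point of $Y_0(q)$ over $W[[z-1]]$, whose two elliptic curves are related to $\mathcal E$ by isogenies of degree prime to $p$. Let $u_s(z)\in W[[z-1]]^\times$ be the value of $u$ at this point, and put
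\[
w_s(z)=z\frac{d}{dz}\log u_s(z)\bmod p.
\]
Under the Kodaira--Spencer map, $(dz/z)^{(p-1)/2}$ corresponds modulo $p$ to a nonzero constant times the Hasse invariant \cite{Ka}. So $w_s^{(p-1)/2}$ is a rational function on a modular curve over $\Fb$, and $w_s$ is algebraic over $\Fb(j(z))$.

\begin{lemma}\label{ST}
There is a compatible system $(\zeta_m)_{m\geq0}$ of primitive $p^m$-th roots of unity such that
\[
u\bigl((s,a)x(fnp^m)\bigr)=u_s^{\Fr^{-m}}(\zeta_m^a)
\]
for all $s$, $a$ and $m$, where $\Fr$ acts on coefficients.
\end{lemma}

\begin{proof}
Let $E_s/W$ be the curve with lattice $s\OK_{fn}$. After scaling by $p^{-m}$, the lattice of $(s,a)x(fnp^m)$ agrees with that of $E_s$ away from $p$. At $p$ it is $\OK_K\otimes\Z_p+\Z_pp^{-m}(a,1)$. So the corresponding curve is the quotient of $E_s$ by the subgroup of $\mu_{p^\infty}\times\Q_p/\Z_p$ generated by $(\zeta_m^a,p^{-m})$, for a compatible system $(\zeta_m)$ that depends only on our trivializations.

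The $p$-divisible group of this quotient is $(\mu_{p^\infty}\times\Q_p)/\Z_p(\zeta_m^a,1)$. Its Serre--Tate parameter is $\zeta_m^a$, after inverting the whole system if the sign convention requires it. On special fibers, the quotient map is the identity on $\mu_{p^\infty}$ and multiplication by $p^m$ on $\Q_p/\Z_p$. It is thus the $m$-th iterated Verschiebung. So the special fiber of the quotient, with its trivializations and its subgroup of order $q$, is the $\Fr^{-m}$-twist of that of $E_s$. The lemma follows because $u$ is defined over $\Z_p$.
\end{proof}

Let $\F$ be the field of constants of $k$, embedded in $\Fb$. For $\ell\in S$ define $Z_\ell:\Delta_\ell\to\F$ by
\[
Z_\ell(\sigma_\ell^i)=i\ \text{ if }\ell\mid n,\qquad Z_\ell(\delta)=\Psi(\delta)^{-1}\ \text{ if }\ell\nmid n.
\]
For $\delta=(\delta_\ell)\in\prod_{\ell\in S}\Delta_\ell$ put $Z(\delta)=\prod_\ell Z_\ell(\delta_\ell)$. Let
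\[
w(z)=\sum_\delta Z(\delta)w_\delta(z).
\]
Theorem \ref{nonvanishing} follows from Propositions \ref{constant} and \ref{nonconstant} below.

\begin{proposition}\label{constant}
If $\loc_\p\kappa(n)=0$, then $w(z)$ is constant.
\end{proposition}

\begin{proof}
Let $\Omega$ be the quotient of $\F[[\cG]]$ by the elements $\delta-\Psi(\delta)$ with $\delta\in\Delta$. Then $\Omega\cong\F[[X]]$, and $\Psi$ embeds $\Omega$ in $k$. So $H^1(K_\p,V^*)=H^1(K_\p,\Omega(1))\otimes_\Omega k$, and the image of $(\kappa_m(n))_m$ in $H^1(K_\p,\Omega(1))$ is killed by a power of $X$. As $X^{p^b}=(1+X)^{p^b}-1$, this image is killed by $g-1$ for all $g$ in an open subgroup of $\cG$. Choose such a $g$ with $\mathbf a(g)\notin\mathbf a(\Delta)$.

Multiplication by $\sum_{\delta\in\Delta}\Psi(\delta)^{-1}\delta$ on $\F[[\cG]]$ factors through $\Omega$. Hence for all $m$
\[
(g-1)\sum_{\delta\in\Delta}\Psi(\delta)^{-1}\delta\,\kappa_m(n)=0\quad\text{in }(K_m\otimes_KK_\p)^\times\otimes\F.
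\]
Lift the elements $\delta$ and $g\delta$ to $\Gal(K[fnp^\infty]/K)$, lifting $\Delta_0$ through its description above. Our embedding sends $K_m(n)$ into $W[\zeta_m][1/p]$, and in $K_m(n)$ the elements $\kappa_m(n)$ and $\mathbf D_ny_m(n)$ differ by a $p$-th power. Expanding $\mathbf D_n$ gives a finite relation
\[
\sum_i\bigl((s_i,a_i)y_m(n)\bigr)\otimes e_i=0\quad\text{in }W[\zeta_m]^\times\otimes\F,
\]
in which $e_i$, $s_i$ and $a_i$ do not depend on $m$. We choose the representatives so that $a_i=a_{i'}$ whenever $a_i/a_{i'}\in U$, and so that $a_i=1$ whenever $a_i\in U$.

Put $d_m=(p-1)p^{m-1}$, so that $W[\zeta_m]/p=\Fb[z]/(z-1)^{d_m}$. The operator $z\frac d{dz}\log$ defines a homomorphism from $W[\zeta_m]^\times$ to $\Fb[z]/(z-1)^{d_m-1}$. By Lemma \ref{ST} it kills the denominator of $(s_i,a_i)y_m(n)$, which is a polynomial in $\zeta_m^p$. Apply this homomorphism to the relation, with $m$ divisible by $[\F:\F_p]$, and then apply $\Fr^m$ to the coefficients. Letting $m$ grow, we obtain
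\[
\sum_ie_ia_iw_{s_i}(z^{a_i})=0\quad\text{in }\Fb[[z-1]].
\]
By Theorem \ref{hida}, the terms with $a_i=1$ add up to a constant. By the choice of $g$, these are the terms coming from $\Delta_0\times G_n$. Their sum is $-w(z)$.
\end{proof}

Let $\mathcal T_\ell$ be the tree of $\Q_\ell^\times$-homothety classes of lattices in $K_\ell$. The group $\Delta_\ell$ acts freely on the orbit of the vertex $[\OK_{fn,\ell}]$. We regard $Z_\ell$ as a function on $\mathcal T_\ell$ that vanishes outside this orbit. It is not identically zero.

\begin{lemma}\label{tree}
The function $Z_\ell$ does not take the same nonzero value at $\ell$ neighbors of a single vertex.
\end{lemma}

\begin{proof}
If $\ell\mid n$, then each nonzero value is taken $(\ell+1)/p<\ell$ times in all. If $\ell\nmid fn$, then $\ell$ ramifies in $K$, and the orbit consists of two adjacent vertices. These have no common neighbor.

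Suppose that $\ell\mid f$. The vertices of the orbit lie at distance $\ord_\ell f\geq1$ from the subtree of $\OK_K$-stable lattices. A vertex outside this subtree has exactly one neighbor closer to the subtree, and its other neighbors are farther away. So if two vertices of the orbit have a common neighbor, it is a $\Delta_\ell$-translate of $[\OK_{f/\ell,\ell}]$. The vertices of the orbit adjacent to such a translate correspond to a coset of $\OK_{f/\ell,\ell}^\times/\OK_{f,\ell}^\times$. This group has order at most $\ell+1$, and $\Psi$ is nontrivial on it by the minimality of $f$. So each value is taken at most $(\ell+1)/2<\ell$ times on the coset.
\end{proof}

\begin{proposition}\label{nonconstant}
The series $w(z)$ is not constant.
\end{proposition}

\begin{proof}
Choose a basis $e_1,e_2$ of $\OK_K$ with $e_1/e_2$ in the upper half plane and $\q^{-1}=\OK_K+\Z e_2/q$. Up to a rational scalar, the lattice $\delta\OK_{fn}$ has a basis $ye_1+xe_2,\ e_2$. Here $y=y(\delta)$ is a positive $S$-unit, and $x=x(\delta)$ lies in $\bigoplus_{\ell\in S}\Q_\ell/\Z_\ell\subset\Q/\Z$. The series $u_\delta(z)$ is the expansion of the modular unit $u(y\tau+x)$ at the point $\tau=e_1/e_2$. All of these units are defined on one geometrically connected modular curve of level prime to $p$.

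On the reduction of this curve, which is irreducible, consider the form of weight two
\[
\omega=\sum_\delta Z(\delta)\,d\log u(y(\delta)\tau+x(\delta)).
\]
Its Serre--Tate expansion is $w(z)\,dz/z$. If $w$ were constant, then $\omega^{(p-1)/2}$ would be a constant multiple of the Hasse invariant. The Fourier expansion of $\omega$ at $\infty$ would then be constant. We show that it is not.

Write $\mathbf e(x)=\exp(2\pi ix)$, and let $\sigma'(r)$ be the sum of the divisors of $r$ that are prime to $q$. Then
\[
\frac{d\log u(y\tau+x)}{2\pi i\,d\tau}=y\Bigl(\frac{q-1}6+4\sum_{r\geq1}\sigma'(r)\mathbf e(rx)\mathbf e(ry\tau)\Bigr).
\]
The integer $\ord_\ell y$ depends only on the vertex of $\mathcal T_\ell$ defined by the lattice. Call it the height of that vertex. Let $h_\ell$ be the least height on the support of $Z_\ell$, and put $y_0=\prod_{\ell\in S}\ell^{h_\ell}$. The vertices of height $h_\ell$ are the classes of the lattices $\langle y_0e_1+xe_2,e_2\rangle$, and they are parametrized bijectively by $x\in\Q_\ell/\Z_\ell$. Let $\phi_\ell(x)$ be the value of $Z_\ell$ at the vertex with parameter $x$.

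Let $r\notin S\cup\{q\}$ be a prime. If $Z(\delta)\neq0$, then $y(\delta)/y_0$ is an integer whose prime factors lie in $S$. So only the terms with $y(\delta)=y_0$ contribute to the coefficient of $\mathbf e(ry_0\tau)$ in $\omega$. This coefficient is therefore
\begin{equation}\label{coefficient}
4y_0(1+r)\prod_{\ell\in S}\ \sum_{x\in\Q_\ell/\Z_\ell}\phi_\ell(x)\mathbf e(rx)\in\Fb.
\end{equation}

The $\ell$ vertices with parameters in $x+\ell^{-1}\Z_\ell/\Z_\ell$ are all neighbors of $\langle\ell y_0e_1+\ell xe_2,e_2\rangle$. By Lemma \ref{tree}, the nonzero function $\phi_\ell$ is not invariant under translation by $1/\ell$. Since $\ell\neq p$, Fourier inversion on a finite subgroup containing $1/\ell$ and the support of $\phi_\ell$ shows that the $\ell$-th sum in \eqref{coefficient} is nonzero for all $r$ in some invertible residue class modulo a power of $\ell$. By Dirichlet's theorem we can choose the prime $r$ in all of these classes, with $r\equiv1\bmod p$. As $p$ is odd, \eqref{coefficient} is then nonzero.
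\end{proof}

\section{Appendix: Automorphic examples}
We construct the families of Theorem \ref{examples} from a congruence between two local types, following an idea of Carayol \cite{Ca}.

\begin{proof}[Proof of Theorem \ref{examples}]
Choose an imaginary quadratic field $K$ of odd discriminant $-D$ in which $p$ splits, and let $\eta_K$ be its quadratic character. If $\gamma=p^{2m}$, put $\ell'=1$ and $\nu=1$. Otherwise put $m=1$, let $p^a$ be the order of $\zeta$, and choose an inert prime $\ell'\equiv1\bmod p^a$ and a character $\nu$ modulo $\ell'$ of order $p^a$. In both cases choose an inert prime $\ell$ with $\ord_p(\ell+1)=m$.

Since $p\nmid|\OK_K^\times|$, there is a character $\theta$ of $\Gal(K[\ell]/K)$ of $p$-power order that is ramified at $\ell$. Let $\theta_\ell$ be the character of $\F_{\ell^2}^\times$ that it defines. Twist a Hida family of tame level $D$ with CM by $K$ by multiplying its Hecke characters by $\theta$. This gives a CM family $\mathbf g$ of tame level $D\ell^2$, whose members are supercuspidal of depth zero at $\ell$.

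Let $\mathbb B$ be the quaternion algebra over $\Q$ ramified at $\ell$ and $\infty$. The members of $\mathbf g$ transfer to $\mathbb B^\times$ by the Jacquet--Langlands correspondence. At $\ell$, the units of the maximal order act on the transfer by $\theta_\ell\oplus\theta_\ell^{-1}$, through their quotient $\F_{\ell^2}^\times$.

Let $U^p$ be the group of units away from $p$ of a completed Eichler order of level $D\ell'$. It has the two characters $\omega_1=\eta_K\theta_\ell$ and $\omega_2=\eta_K\nu$, where $\eta_K$ and $\nu$ are evaluated on lower right entries. Let $\OK$ be the ring of integers of a finite extension of $\Q_p$ containing their values, with uniformizer $\varpi$. Then $\omega_1\equiv\omega_2\bmod\varpi$.

Consider the functions $\mathbb B^\times\backslash\widehat{\mathbb B}^\times/U_1(p^r)\to\OK$ that transform under $U^p$ by $\omega_i$. Let $M_i$ be the inverse limit over $r$ of the ordinary parts of these spaces. By Hida's theory \cite{H88}, the module $M_i$ is finite and free over $\OK[[T]]$, and it specializes to the spaces of ordinary forms of each weight. For large $r$ the group $U^pU_1(p^r)$ acts freely on $\mathbb B^\times\backslash\widehat{\mathbb B}^\times$. Hence $M_1/\varpi\cong M_2/\varpi$, compatibly with the Hecke operators away from $D\ell\ell'p$.

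The eigensystem of $\mathbf g$ occurs in $M_1$. Apply the Deligne--Serre lifting lemma to $M_2$ over the discrete valuation ring $\OK[[T]]_{(\varpi)}$. It gives an eigensystem in $M_2$ that is congruent to that of $\mathbf g$ modulo a height one prime $\Pp$ above $p$. By Jacquet--Langlands, this is the eigensystem of a cuspidal Hida family $F$ of tame level dividing $D\ell\ell'$.

The members of $F$ are twists of the Steinberg representation at $\ell$. So $\overline I_\ell$ is infinite, $F$ does not have CM, and $\gamma_\ell=(\ell+1)^2$. The congruence shows that $\rho_\Pp$ is induced from $K$. At a prime $r\mid D\ell'$, the conductor exponent is at most one and the Nebentypus is ramified. So inertia acts through $1\oplus\eta_K$ if $r\mid D$, and through $1\oplus\nu^{\pm1}$ if $r=\ell'$. Hence $\gamma_r=0$ for $r\mid D$. If $\ell'\neq1$, then $\rho(D_{\ell'})$ is diagonalizable, so its trace does not vanish identically outside $G_K$, and we may take $\gamma_{\ell'}=\zeta+\zeta^{-1}-2$. This number divides $p$.

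In both cases $\gamma(F,K)$ is a unit multiple of $\gamma$, and Theorem \ref{main} completes the proof.
\end{proof}

\end{document}
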